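\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\eps}{\varepsilon}

\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\newtheorem{maincor}[mainthm]{Corollary}
\newtheorem{lemma}{Lemma}[section]
\numberwithin{equation}{section}

\title{Zero-curvature geodesics on smooth non-flat surfaces are closed}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $M$ be a closed connected surface with a $C^{10}$ Riemannian metric whose Gaussian curvature $K$ is not identically zero. We prove that every geodesic along which $K$ vanishes is closed, and that these geodesics have bounded length. No assumption is made on the sign of $K$, and the bound persists under $C^4$-small perturbations of the metric. In nonpositive curvature this solves, for $C^{10}$ and in particular for smooth metrics, a problem of Katok, Rodriguez Hertz and Burns.
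\end{abstract}

\maketitle

\section{Introduction}

Throughout, $(M,g)$ is a closed connected Riemannian surface with Gaussian curvature $K$ and unit tangent bundle $\pi:SM\to M$. Geodesics are defined on $\R$ and have unit speed. We call a geodesic $\gamma$ \emph{flat} if $K(\gamma(t))=0$ for all $t\ge0$. (One usually requires this for all $t\in\R$; we need only the weaker condition.) The length and the free homotopy class of a closed geodesic refer to its least period.

\subsection*{Previous results}
Suppose that $M$ has genus at least two and $K\le0$. The main theorem of F.~Rodriguez Hertz \cite{RH} states that the geodesics lying in flat strips are closed and belong to finitely many homotopy classes. For the closing of flat strips see also Cao--Xavier \cite{CX} and Coud\`ene--Schapira \cite{CS}. Problem~1 of \cite{RH} asks for the same conclusions for \emph{all} flat geodesics. This problem is attributed to A.~Katok in \cite{RRW}. It also appears as a question of Burns in \cite{BM}, and for smooth metrics it is Conjecture~1.1 of \cite{WLW}. The best results we know are the following.

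\begin{itemize}
\item For smooth metrics, a non-closed flat geodesic cannot be asymptotic to a closed geodesic (Ruggiero \cite{Ru}).
\item For smooth metrics, the answer is positive if $\{K<0\}$ has finitely many connected components. This is due to Wu \cite{Wu}; an unpublished proof by Brin, Burago and Ivanov is reported in \cite{RRW}. Wu, Liu and Wang \cite{WLW} extended it to surfaces without focal points.
\item For $C^{3+\mathrm{Lip}}$ metrics, the flat geodesics have zero Liouville measure, so the geodesic flow is ergodic (F.~Rodriguez Hertz, J.~Rodriguez Hertz and Wu \cite{RRW}; see also Lefeuvre \cite{Le}).
\item The answer is negative in low regularity. Qiu \cite{Qiu} constructed a $C^{3,1/3}$ metric with $K\le 0$ and a non-closed flat geodesic.
\end{itemize}
The problem is recorded as open in higher regularity in \cite{RRW}.

\subsection*{New results}
We solve the problem for $C^{10}$ metrics, with no assumption on the sign of $K$, on the set $\{K<0\}$, or on the genus.

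\begin{mainthm}\label{A}
Let $g$ be a $C^{10}$ metric on a closed connected surface, with $K\not\equiv0$. There is $L<\infty$ such that every flat geodesic is closed and has length at most $L$. In particular, the flat geodesics lie in finitely many free homotopy classes.

Moreover, $L$ can be chosen so that the same holds for every $C^4$ metric in a $C^4$-neighborhood of $g$.
\end{mainthm}

The flat torus shows that $K\not\equiv0$ is needed. By Qiu's example, $C^{10}$ cannot be replaced by $C^3$. We do not determine the optimal regularity between the two.

The main step is a closing criterion that holds for $C^2$ metrics.

\begin{mainthm}\label{B}
Let $g$ be a $C^2$ metric on a closed connected surface, with $K\not\equiv 0$. Let $\gamma$ be a geodesic, let $Z$ be the closure of $\gamma([0,\infty))$, and suppose that
\[
\kappa(r):=\sup\{|K(x)|:\dist(x,Z)\le r\}=o(r^8)\qquad\text{as }r\to0 .
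\]
Then $\gamma$ is closed.
\end{mainthm}

For a geodesic in the interior of a flat strip, $\kappa(r)=0$ for small $r$. So Theorem~\ref{B} contains the closing theorem for flat strips in its original $C^2$ regularity.

It is also conjectured in \cite{RH} that the number of homotopy classes of flat strips is bounded in terms of the genus, the area, the systole and $\min K$. We obtain such a bound for all flat geodesics, at the price of letting it depend on derivatives of $K$.

\begin{maincor}\label{C}
Let $\chi(M)\neq0$ and $Q\ge 1$. Consider the smooth metrics on $M$ with area at most $Q$, injectivity radius at least $1/Q$, and $|\nabla^jK|\le Q$ for $0\le j\le10$. The lengths of the flat geodesics of such a metric, and the number of their free homotopy classes, are bounded in terms of $M$ and $Q$.
\end{maincor}

\begin{maincor}\label{D}
Let $M$ be a smooth closed surface of genus at least two without focal points. The set of unit vectors tangent to flat geodesics consists of finitely many periodic orbits and finitely many families of periodic orbits, each filling a flat cylinder. The geodesic flow is ergodic for the Liouville measure.
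\end{maincor}

For $K\le0$ the ergodicity is the theorem of \cite{RRW}. That paper also announces work with Pesin on surfaces without focal points.

\subsection*{Method}
Suppose that the geodesic in Theorem~\ref{B} is not closed. If it returned too soon to a nearby, almost parallel position, it would continue to run beside itself and would sweep out the whole surface, including points where $K\neq0$ (Section~\ref{s:return}). This is a quantitative relative of Ruggiero's obstruction to spiralling. It implies that an invariant measure $m$ generated by $\gamma$ has very few pairs of nearby, almost parallel vectors.

On the other hand, an integration by parts on $SM\times SM$ shows that essentially only such pairs contribute to the Dirichlet energy of the smoothed projection of $m$ (Section~\ref{s:energy}). So this projection is almost constant. That is impossible, because it vanishes on a fixed ball.

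The plan of smoothing an invariant object and showing that its projection has vanishing gradient is that of \cite{RRW}. There it is carried out for an invariant $L^2$ function, using Fourier modes and the heat flow. The two lemmas just described allow us to treat singular measures.

\section{Conventions and Fermi coordinates}\label{s:conv}

In proving Theorems~\ref{A} and~\ref{B} we may pass to a double cover and rescale. So we assume that $M$ is oriented, that $g$ has injectivity radius at least $10$, and that
\begin{equation}\label{norm}
|K|\le1,\qquad \diam M\le D,\qquad K\text{ has no zero in }B(x_0,\rho),
\end{equation}
where $D\ge1$, $x_0\in M$ and $0<\rho\le1/8$. We choose the scale, $D$ and $\rho$ so that \eqref{norm} also holds for all metrics $C^2$-close to $g$.

Sections~\ref{s:conv}--\ref{s:B} use only $g\in C^2$. In this regularity the geodesic flow, the exponential map and parallel transport along geodesics are $C^1$, and the Jacobi equation holds. The distance from a point is $C^2$ on the punctured injectivity ball, since its gradient is $C^1$.

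Let $\gamma$ be a geodesic, and let $v^\perp$ denote the rotation of a vector $v$ by $\pi/2$. Put
\[
\Phi(t,y)=\exp_{\gamma(t)}\bigl(y\,\gamma'(t)^\perp\bigr),\qquad (t,y)\in\Sigma:=\R\times(-\tfrac12,\tfrac12).
\]
Then $\Phi^*g=J^2dt^2+dy^2$, where $J_{yy}=-KJ$, $J(t,0)=1$ and $J_y(t,0)=0$. Since $|K|\le1$, comparison gives $\frac12\le J\le2$ and $|J_y/J|\le1$. Thus $\Phi$ is an orientation-preserving local diffeomorphism, and a path in $M$ can be lifted to $\Sigma$ as long as the lift stays away from $|y|=\frac12$.

The \emph{normal segment to $(t,y)$} is the set of points $\Phi(t,u)$ with $u$ between $0$ and $y$. If $|K|\le\kappa$ on it, then
\begin{equation}\label{J}
|J_y(t,y)|\le2\kappa|y|,\qquad |J(t,y)-1|\le\kappa y^2 .
\end{equation}
We measure angles in the orthonormal frame $(J^{-1}\partial_t,\partial_y)$. Along any curve in $\Sigma$, the angle $\alpha$ of a parallel vector field satisfies
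\begin{equation}\label{conn}
d\alpha=J_y\,dt .
\end{equation}

A \emph{return} of $\gamma$ is a quadruple $(t,s,y,\alpha)$, with $s>t\ge0$, $|y|<\frac12$ and $|\alpha|<\frac\pi2$, such that $\gamma(s)=\Phi(t,y)$ and $\gamma'(s)$ has angle $\alpha$ in the frame at $(t,y)$. Its \emph{lag} is $s-t$. If $y=\alpha=0$, then $\gamma$ is closed and the lag is a period.

Given a return, lift $\gamma$, starting at time $s$, to $\Sigma$ through $(t,y)$, and parametrize the lift by the first coordinate. We obtain a family of returns $(t,s(t),y(t),\alpha(t))$, which we call the \emph{companion} of the given return. It continues as long as $|y|$ and $|\alpha|$ stay away from $\frac12$ and $\frac\pi2$, and it satisfies
\begin{equation}\label{ode}
y'=J\tan\alpha,\qquad \alpha'=J_y,\qquad s'=J/\cos\alpha .
\end{equation}

\section{A close return forces curvature}\label{s:return}

\begin{lemma}\label{return}
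There are $N\ge1$ and $c\in(0,1)$, depending only on $D$ and $\rho$, with the following property. Let a $C^2$ metric satisfy \eqref{norm}, and let $\gamma$ be a flat geodesic with a return $(t_0,t_0+p,y_0,\alpha_0)$ such that $p\ge1$ and
\[
0<\sigma:=\max\bigl(|y_0|,\sqrt{p|\alpha_0|}\bigr)\le c .
\]
Then $\gamma$ has a return $(t,s,y,\alpha)$ with
\begin{equation}\label{boot}
|y|\le6N\sigma,\qquad|\alpha|\le2\sigma^2/p,\qquad|s-t-p|\le\tfrac12,
\end{equation}
such that $|K|>c\,\sigma^2/p^2$ at some point of the normal segment to $(t,y)$.
\end{lemma}

\begin{proof}
Take $N=100D$. We require $12Nc\le\rho$, and impose further smallness conditions on $c$ below. In this proof $C$ denotes constants depending only on $N$. Shifting time, we assume $t_0=0$. Put $\ell=p/\sigma\ge p$, so that $|\alpha_0|\le\sigma^2/p=\sigma/\ell$. Suppose that the conclusion fails. Then $|K|\le c/\ell^2$ on the normal segment of every return satisfying \eqref{boot}.

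\smallskip
\emph{Step 1: the companion is almost linear.}
Let $[0,T]$ be the largest initial subinterval of $[0,4N\ell]$ on which the companion exists and satisfies \eqref{boot}. On it, \eqref{J} and \eqref{ode} give
\begin{align*}
|\alpha'|&\le 12Nc\,\sigma/\ell^2,\\
|y'-\alpha|&\le C(y^2+\alpha^2)|\alpha|\le Cc\,\sigma/\ell,\\
|s'-1|&\le C(y^2/\ell^2+\alpha^2)\le C\sigma^2/\ell^2 .
\end{align*}
Integrating over a time at most $4N\ell$, we get
\[
|\alpha-\alpha_0|\le Cc\,\sigma/\ell,\qquad |y-y_0-\alpha_0t|\le Cc\,\sigma,\qquad|s-t-p|\le Cc .
\]
Choose $c$ so that $Cc\le\frac14$ in these three bounds. Since $|y_0+\alpha_0t|\le(1+4N)\sigma$, all inequalities in \eqref{boot} are strict on $[0,T]$. Hence $T=4N\ell$.

If $|\alpha_0|\ge\sigma/(2N\ell)$, put $I=[3N\ell,4N\ell]$. Otherwise $p|\alpha_0|<\sigma^2$, so $|y_0|=\sigma$, and we put $I=[0,N\ell]$. In both cases $|y_0+\alpha_0t|\ge\sigma/2$ on $I$. After reversing the orientation of $M$ if necessary, we have
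\begin{equation}\label{gap}
\sigma/4\le y(t)\le6N\sigma\quad\text{for all }t\in I,\qquad |I|=100D\ell .
\end{equation}

\smallskip
\emph{Step 2: a neighboring strand is closer to $x_0$.}
Let $t_*$ be the midpoint of $I$ and let $\eps=1/(20\ell)$. Let $t_1$ minimize
\[
G(t)=\dist(x_0,\gamma(t))+\eps|t-t_*|,\qquad t\ge0 .
\]
From $G(t_1)\le G(t_*)\le D$ we get $|t_1-t_*|\le20D\ell$. So $t_1$ lies in $I$, at distance at least $30D\ell\ge p+2$ from its endpoints.

Let $\eta$ be a minimizing geodesic segment from $\gamma(t_1)$ to $x_0$. Its length is at least $\rho$, because $\gamma$ is flat. The first variation inequality gives, for $u\to0$ of either sign,
\[
\dist(x_0,\gamma(t_1+u))\le\dist(x_0,\gamma(t_1))-u\langle\eta'(0),\gamma'(t_1)\rangle+o(u).
\]
By minimality of $G(t_1)$, it follows that $|\langle\eta'(0),\gamma'(t_1)\rangle|\le\eps\le c$.

If $\eta'(0)$ points to the left of $\gamma'(t_1)$, lift $\eta$ to $\Sigma$ starting at $(t_1,0)$. If it points to the right, use \eqref{boot} and the intermediate value theorem to write $t_1=s(t_2)$ with $|t_1-t_2-p|\le\frac12$, and lift $\eta$ starting at $(t_2,y(t_2))$. For small $c$, the initial angle of the lift is within $\frac18$ of $\pi/2$ in the first case, and within $\frac18$ of $-\pi/2$ in the second.

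By \eqref{conn}, this angle changes at rate at most $|J_y/J|\le1$ per unit length. Hence, up to length $\rho\le\frac18$, the lift stays in $\Sigma$ and its $t$-coordinate changes by at most $\frac14$, so it stays over $I$. Its $y$-coordinate increases in the first case and decreases in the second, at speed at least $\frac12$.

By \eqref{gap}, the lift therefore crosses the region between the axis $y=0$ and the graph of the companion. It reaches the opposite side at a length $h$ with
\[
\sigma/4\le h\le12N\sigma\le\rho .
\]
Both sides project into $\gamma$. By \eqref{boot}, $\eta(h)=\gamma(t_3)$ for some $t_3\ge0$ with $|t_3-t_1|\le p+1\le 2p$. Thus
\[
G(t_3)\le G(t_1)-h+2p\eps\le G(t_1)-\frac\sigma4+\frac\sigma{10}<G(t_1),
\]
a contradiction.
\end{proof}

\section{An energy inequality for invariant measures}\label{s:energy}

Fix a smooth radial function $\varphi\ge0$ on $\R^2$ that has integral one, is supported in the open unit disc, and is constant near the origin. Put $\varphi_r=r^{-2}\varphi(\cdot/r)$. We also regard radial functions as functions of the radius.

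For $v,w\in SM$ put $\delta=\delta(v,w)=\dist(\pi v,\pi w)$. When $\delta<1$, parallel transport $w$ to $\pi v$ along the minimizing geodesic, and let $\theta=\theta(v,w)\in\R/2\pi\Z$ be the oriented angle from the resulting vector to $v$.

\begin{lemma}\label{energy}
Let $Z\subset M$ be compact, and let $m$ be a probability measure on $\pi^{-1}(Z)$ that is invariant under the geodesic flow. Let $0<r,\tau\le\frac1{10}$, and suppose that $|K|\le\kappa\le1$ on the $4r$-neighborhood of $Z$. Then the function
\[
f_r(z)=\int\varphi_r\bigl(\dist(z,\pi v)\bigr)\,dm(v)
\]
satisfies
\begin{equation}\label{E}
\int_M|\nabla f_r|^2\,dA\le\frac{C}{r^4}\iint_{\delta\le2r}\frac{\tau^2+\kappa r^2}{\tau^2+\sin^2\theta}\,dm(v)\,dm(w),
\end{equation}
where $C$ depends only on $\varphi$.
\end{lemma}

\begin{proof}
All implied constants depend only on $\varphi$. In geodesic polar coordinates $(\varrho,\omega)$ about a point the metric is $d\varrho^2+j^2d\omega^2$. Along a radial segment of length at most $4r$ on which $|K|\le\kappa$, the Jacobi equation gives
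\begin{equation}\label{polar}
j=\varrho\bigl(1+O(\kappa\varrho^2)\bigr),\qquad \frac1j=\frac1\varrho+O(\kappa\varrho),\qquad\frac{j_\varrho}j=\frac1\varrho+O(\kappa\varrho).
\end{equation}
Let $\psi=\varphi_r*\varphi_r$ be the Euclidean convolution. It is radial and supported in the open disc of radius $2r$. Put $q(\varrho)=\psi'(\varrho)/\varrho$, which is again a smooth radial function on $\R^2$. With $\Delta_0$ the Euclidean Laplacian, scaling gives
\begin{equation}\label{q}
q=O(r^{-4}),\qquad\Delta_0\psi=2q+\varrho q'=O(r^{-4}).
\end{equation}

\smallskip
\emph{Step 1: the energy as an integral over pairs.}
Integration by parts gives
\[
\int_M|\nabla f_r|^2dA=\iint E(\pi v,\pi w)\,dm(v)\,dm(w),
\]
where
\[
E(x,x')=-\int_M\varphi_r(\dist(z,x'))\,\Delta_z\varphi_r(\dist(z,x))\,dA(z).
\]
This kernel vanishes if $\dist(x,x')>2r$. Otherwise, for $x\in Z$, write $z=\exp_x\zeta$ and $x'=\exp_x\xi$, with $|\zeta|\le r$ and $|\xi|\le2r$. By \eqref{polar},
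\begin{gather*}
\dist(z,x')=|\zeta-\xi|+O(\kappa r^3),\qquad dA=(1+O(\kappa r^2))\,d\zeta,\\
\Delta_z\varphi_r(\dist(z,x))=\Delta_0\varphi_r(\zeta)+O(\kappa r^{-2}).
\end{gather*}
Hence $E(x,x')=-\Delta_0\psi(\xi)+O(\kappa r^{-2})$, and
\begin{equation}\label{pairs}
\int_M|\nabla f_r|^2\,dA=\iint_{\delta\le2r}\bigl(-\Delta_0\psi(\delta)+O(\kappa r^{-2})\bigr)\,dm\,dm .
\end{equation}

\smallskip
\emph{Step 2: the kernel is almost a sum of flow derivatives.}
Let $X_1$ and $X_2$ denote differentiation along the geodesic flow in $v$ and in $w$. Suppose that $\pi v\in Z$ and $0<\delta\le2r$. Let $e$ be the unit tangent field of the minimizing geodesic from $\pi w$ to $\pi v$. Let $a$ be the oriented angle from $e$ to $v$, and $b$ the oriented angle from $e$ to $w$. Then $\theta=a-b$.

In polar coordinates about $\pi w$ we have $X_1\delta=\cos a$, $X_1a=-(j_\varrho/j)\sin a$ and $X_1b=-(1/j)\sin a$. The analogous formulas for $X_2$ come from polar coordinates about $\pi v$. By \eqref{polar},
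\begin{align*}
X_1\delta&=\cos a,& X_1a&=-\frac{\sin a}\delta+O(\kappa\delta),& X_1b&=-\frac{\sin a}\delta+O(\kappa\delta),\\
X_2\delta&=-\cos b,& X_2a&=\frac{\sin b}\delta+O(\kappa\delta),& X_2b&=\frac{\sin b}\delta+O(\kappa\delta).
\end{align*}
Put $A_1=\delta\sin b$ and $A_2=\delta\sin a$. For $i=1,2$ it follows that
\begin{equation}\label{XA}
X_iA_i=-\sin\theta+O(\kappa r^2),\qquad X_i\theta=O(\kappa r),\qquad A_1X_1\delta+A_2X_2\delta=-\delta\sin\theta .
\end{equation}
Define
\[
H(\theta)=\frac{\sin\theta}{\tau^2+\sin^2\theta},\qquad F_i=A_i\,q(\delta)\,H(\theta),
\]
with $F_i=0$ where $\delta\ge2r$. These are $C^1$ functions on all of $SM\times SM$, including the set $\delta=0$, because
\[
A_1=\det(\exp_{\pi w}^{-1}\pi v,\;w),\qquad A_2=-\det(\exp_{\pi v}^{-1}\pi w,\;v).
\]
Both $|H|$ and $|H'|$ are at most $(\tau^2+\sin^2\theta)^{-1}$. So \eqref{q} and \eqref{XA} give
\[
X_1F_1+X_2F_2=-(2q+\delta q')\,H(\theta)\sin\theta+O\Bigl(\frac1{r^{4}}\cdot\frac{\kappa r^2}{\tau^2+\sin^2\theta}\Bigr).
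\]
Since $H(\theta)\sin\theta=1-\tau^2/(\tau^2+\sin^2\theta)$, we conclude that
\begin{equation}\label{cob}
X_1F_1+X_2F_2=-\Delta_0\psi(\delta)+O\Bigl(\frac1{r^{4}}\cdot\frac{\tau^2+\kappa r^2}{\tau^2+\sin^2\theta}\Bigr).
\end{equation}
By continuity in $w$, this also holds when $\delta=0$.

The left side of \eqref{cob} vanishes for $\delta>2r$. Its integral with respect to $m\times m$ is zero, because $m$ is invariant. Integrate \eqref{cob} over $\{\delta\le 2r\}$ and substitute in \eqref{pairs}. This gives \eqref{E}, where the error term of \eqref{pairs} is absorbed because $\tau^2+\sin^2\theta\le2$.
\end{proof}

\section{Proof of Theorem \ref{B}}\label{s:B}

The hypothesis implies that $K=0$ on $Z$. So $\gamma$ is flat and $Z$ is disjoint from $B(x_0,\rho)$. Suppose that $\gamma$ is not closed. Let $m$ be a weak limit, along a sequence $T\to\infty$, of the normalized time measures on the orbit segments $\gamma'([0,T])$. It is an invariant probability measure on $\pi^{-1}(Z)$.

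Fix $\lambda\ge1$. For $r>0$ put
\[
\tau=r^5/\lambda,\qquad P=\lambda r^{-3},\qquad\text{so that }P\tau=r^2 .
\]
For $v\in SM$ consider the open set
\[
U(v)=\{w\in SM:\ \delta(v,w)<3r,\ |\theta(v,w)|<\tau\}.
\]
We claim that if $r$ is small enough, depending on $\lambda$, then
\begin{equation}\label{box}
m(U(v))\le6r^4/\lambda\qquad\text{for all }v\in SM .
\end{equation}

Suppose that $\gamma'(t),\gamma'(s)\in U(v)$, where $t\ge1$ and $2\le s-t\le P$. Join $\gamma(t)$ to $\pi v$, and $\pi v$ to $\gamma(s)$, by minimizing geodesics. This path has length less than $6r$. Lift it to $\Sigma$ starting at $(t,0)$, and let $(t_0,y_0)$ be the endpoint. The lift stays in $|y|\le6r$, and its first coordinate has total variation at most $12r<1$.

By \eqref{J} and \eqref{conn}, the parallel transport of $\gamma'(t)$ along the lift ends with an angle of absolute value at most $144\,\kappa(6r)r^2$. This is at most $\tau$ for small $r$. By the definition of $U(v)$, the transported vector makes an angle less than $2\tau$ with $\gamma'(s)$. We have found a return $(t_0,s,y_0,\alpha_0)$ with lag $p\in[1,2P]$, with $|y_0|\le6r$ and with $|\alpha_0|\le3\tau$. Therefore
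\[
0<\sigma=\max\bigl(|y_0|,\sqrt{p|\alpha_0|}\bigr)\le6r,
\]
where $\sigma>0$ because $\gamma$ is not closed. For small $r$, Lemma~\ref{return} gives $\kappa(6N\sigma)>c\sigma^2/p^2$. Hence
\[
\frac{\kappa(6N\sigma)}{\sigma^8}>\frac c{p^2\sigma^6}\ge\frac c{4\cdot6^6\lambda^2}.
\]
For small $r$ this is impossible, since $\sigma\le 6r$ and $\kappa(u)=o(u^8)$.

So in any interval of length $P$ contained in $[1,\infty)$, any two times at which $\gamma'$ visits $U(v)$ differ by less than $2$. Geodesic segments of length less than $2$ are minimizing, so these times in fact differ by less than $6r$. The upper asymptotic frequency of visits to $U(v)$ is thus at most $6r/P$. Since $U(v)$ is open, \eqref{box} follows.

Now fix $v$, and cover the circle by the arcs $I_k=\{\theta:|\theta-k\tau|<\tau\}$, where $k\in\Z$ and $|k|\le\pi/\tau$. The set of $w$ with $\delta(v,w)\le2r$ and $\theta(v,w)\in I_k$ lies in $U(v_k)$, where $v_k$ is $v$ rotated by $-k\tau$. Grouping the arcs by their distance from $\{0,\pi\}$ gives
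\[
\sum_k\sup_{\theta\in I_k}\frac{\tau^2}{\tau^2+\sin^2\theta}\le C\sum_{n\ge0}\frac1{1+n^2},
\]
with an absolute constant $C$. For small $r$ we also have $\kappa(4r)r^2\le r^{10}/\lambda^2=\tau^2$. Lemma~\ref{energy} and \eqref{box} now give
\[
\limsup_{r\to0}\int_M|\nabla f_r|^2\,dA\le C'/\lambda,
\]
where $C'$ depends only on $\varphi$. The functions $f_r$ do not depend on $\lambda$, and $\lambda$ is arbitrary. So $\|\nabla f_r\|_{L^2}\to0$.

By \eqref{polar}, $\int_Mf_r\,dA\to1$. The Poincar\'e inequality on the connected surface $M$ then shows that $f_r$ converges in $L^2$ to the constant $1/\operatorname{Area}(M)$. But $f_r=0$ on $B(x_0,\rho/2)$ for $r<\rho/2$. This contradiction proves Theorem~\ref{B}.\qed

\section{Flat geodesics near a closed geodesic}

\begin{lemma}\label{local}
Let $g$ be a $C^4$ metric normalized as in Section~\ref{s:conv}, and let $g_n\to g$ in $C^4$. Let $\gamma_n$ be a flat geodesic of $g_n$. Suppose that $\gamma_n'(0)\to v$, and that the $g$-geodesic tangent to $v$ has a period $P\ge2$, not necessarily its least one. Then, for all large $n$, the geodesic $\gamma_n$ is closed and has length at most $2P+2$.
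\end{lemma}

\begin{proof}
Suppose not. Passing to a subsequence, we assume that no $\gamma_n$ has a period in $(0,2P+2]$. Write $K_n$ for the curvature of $g_n$ and $\Phi_n$ for the Fermi map of $\gamma_n$. We use the following observation twice.

\smallskip
\noindent$(*)$\ \emph{Suppose that $t_n\ge0$, that $\gamma_n'(t_n)\to w$, and that the $g$-geodesic tangent to $w$ has period $p>0$. Then for large $n$ there are returns $(t_n,s_n,y_n,\alpha_n)$ of $\gamma_n$ with $s_n-t_n\to p$ and $(y_n,\alpha_n)\to0$.}
\smallskip

Indeed, the curves $\gamma_n(t_n+p+\cdot)$ and $\Phi_n(t_n,\cdot)$ converge locally in $C^1$ to the $g$-geodesics tangent to $w$ and $w^\perp$. These cross orthogonally at parameter $0$, and a transverse intersection persists under $C^1$-small perturbations.

Apply $(*)$ with $t_n=0$. We obtain returns with lags $p_n\to P$ whose sizes $\sigma_n$, defined as in Lemma~\ref{return}, tend to $0$. Our assumption implies $\sigma_n>0$. By Lemma~\ref{return} there are new returns $(t_n,s_n,y_n,\alpha_n)$, and numbers $u_n$ between $0$ and $y_n$, such that $\alpha_n\to0$, $|s_n-t_n-p_n|\le\frac12$, and
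\begin{equation}\label{big}
|y_n|\le6N\sigma_n,\qquad|K_n(\Phi_n(t_n,u_n))|>c\,\sigma_n^2/p_n^2 .
\end{equation}
Along a subsequence, $\gamma_n'(t_n)\to w$ and $s_n-t_n\to p\in[P-\frac12,P+\frac12]$. Then also $\gamma_n'(s_n)\to w$, so the $g$-geodesic tangent to $w$ has period $p$. Apply $(*)$ with the period $2p$. We obtain further returns $(t_n,\hat s_n,\hat y_n,\hat\alpha_n)$ with $\hat s_n-t_n\to2p$ and
\[
e_n:=\max(|y_n|,|\hat y_n|)\to0 .
\]

Fix a large $n$. The three pairs $(0,0)$, $(y_n,\alpha_n)$ and $(\hat y_n,\hat\alpha_n)$ are distinct. Otherwise one of $s_n-t_n$, $\hat s_n-t_n$, $\hat s_n-s_n$ would be a period of $\gamma_n$ in $(0,2P+2]$. Let $y(t)$ and $\hat y(t)$ be the heights of the companions of our two returns. By \eqref{ode}, any two of the functions $0,y,\hat y$ differ at $t_n$ either in value or in derivative. So they take three distinct values at every $t>t_n$ close to $t_n$.

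Since $\gamma_n$ is flat, these values are zeros of $u\mapsto K_n(\Phi_n(t,u))$. By Rolle's theorem, the second derivative of this function vanishes somewhere between them. Letting $t\downarrow t_n$, we see that the second derivative of
\[
k_n(u):=K_n(\Phi_n(t_n,u))
\]
has a zero in $[-e_n,e_n]$.

Now $k_n''$ is the $g_n$-Hessian of $K_n$, evaluated on the tangent of the geodesic $\Phi_n(t_n,\cdot)$. Because $g_n\to g$ in $C^4$, these Hessians converge uniformly to the continuous Hessian of $K$. Hence $\max_{|u|\le e_n}|k_n''(u)|\to0$. Since $k_n(0)=k_n(y_n)=0$, we get
\[
|k_n(u_n)|\le y_n^2\max_{|u|\le e_n}|k_n''(u)|=o(\sigma_n^2).
\]
As $p_n$ is bounded, this contradicts \eqref{big}.
\end{proof}

\section{Proofs of Theorem \ref{A} and the corollaries}

\begin{proof}[Proof of Theorem~\ref{A}]
Here $g$ is $C^{10}$, so $K$ is $C^8$.

\smallskip
\emph{Step 1: if $Y\subset SM$ is a compact minimal set of the geodesic flow and $K=0$ on $\pi(Y)$, then $Y$ is a periodic orbit.}

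Suppose not. Let $v\in Y$, and let $\gamma$ be the geodesic with $\gamma'(0)=v$. It is flat, recurrent and not closed. So it has returns $(0,s_n,y_n,\alpha_n)$ with $s_n\to\infty$ and $(y_n,\alpha_n)\to0$. By \eqref{J}, \eqref{ode} and Gronwall's inequality, their companions are defined on $[0,1]$ for large $n$, and $y_n(t)\to0$ uniformly there. Each function $y_n(\cdot)$ has only simple zeros, because $\gamma$ is not closed.

Thus, for all but countably many $t\in[0,1]$, the numbers $y_n(t)$ are nonzero zeros of $u\mapsto K(\Phi(t,u))$ that tend to $0$. For such $t$, all derivatives of this function of order at most $8$ vanish at $u=0$. By continuity the same holds for $t=0$. Since $v$ was arbitrary,
\[
\nabla^jK(v^\perp,\dots,v^\perp)=0\qquad\text{for all }v\in Y\text{ and }0\le j\le8 .
\]
Taylor's formula and the uniform continuity of $\nabla^8K$ give
\[
K\bigl(\exp_{\pi v}(uv^\perp)\bigr)=o(u^8)\qquad\text{as }u\to0,\text{ uniformly in }v\in Y .
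\]

Given $x\in M$, choose $v\in Y$ with $\pi v$ nearest to $x$. The geodesic tangent to $v$ stays in $\pi(Y)$, so a minimizing segment from $\pi v$ to $x$ is orthogonal to $v$. That is, $x=\exp_{\pi v}(uv^\perp)$ with $|u|=\dist(x,\pi(Y))$. Hence every geodesic tangent to $Y$ satisfies the hypothesis of Theorem~\ref{B}, and is closed. This is a contradiction.

\smallskip
\emph{Step 2: every flat geodesic $\gamma$ of $g$ is closed.}

The $\omega$-limit set of $\gamma'(0)$ is nonempty, compact and invariant, and $K$ vanishes on its projection. It contains a minimal set, which is a periodic orbit by Step~1. So there are $t_n\to\infty$ such that $\gamma'(t_n)$ converges to a periodic vector. Lemma~\ref{local}, with $g_n=g$ and $\gamma_n=\gamma(t_n+\cdot)$, shows that $\gamma$ is closed.

\smallskip
\emph{Step 3: the uniform bound.}

Suppose that no $L$ works on any $C^4$-neighborhood of $g$. Then there are metrics $g_n\to g$ in $C^4$, possibly equal to $g$, and flat geodesics $\gamma_n$ of $g_n$ with no period in $(0,n]$. Along a subsequence, $\gamma_n'(0)\to v$. The $g$-geodesic tangent to $v$ is flat by continuity, so it is closed by Step~2. By Lemma~\ref{local}, the $\gamma_n$ with $n$ large are closed and have bounded length. This is a contradiction.

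Finally, a compact manifold has only finitely many free homotopy classes containing a loop of length at most $L$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{C}]
We use the Cheeger--Gromov compactness theorem in the following form (see \cite{HH}): any sequence of smooth metrics on $M$ satisfying the stated bounds has a subsequence that, after pulling back by diffeomorphisms, converges in $C^{10}$ to a $C^{10}$ metric.

If the corollary failed, there would thus be a convergent sequence $g_n\to g$ along which either the lengths of the flat geodesics or the number of their classes tends to infinity. By Gauss--Bonnet, the curvature of $g$ is not identically zero. Let $L$ be given by Theorem~\ref{A} for $g$. For large $n$, all flat geodesics of $g_n$ have $g_n$-length at most $L$, and hence $g$-length at most $2L$. They therefore lie in a fixed finite set of free homotopy classes, a contradiction.
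\end{proof}

\begin{proof}[Proof of Corollary~\ref{D}]
Wu, Liu and Wang prove the following for smooth closed surfaces of genus at least two without focal points. If every geodesic on which $K$ vanishes identically is closed, then the set $\Lambda$ of their unit tangent vectors has the stated finite decomposition \cite[Theorem~1.7]{WLW}. In particular $\Lambda$ then has zero Liouville measure, and this implies ergodicity by Pesin's theorem \cite[Theorems~1.3 and~1.4]{WLW}. Theorem~\ref{A} supplies the hypothesis.
\end{proof}

\end{document}
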